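\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{assum}{Assumption}
\newtheorem{defn}{Definition}
\newtheorem{rem}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\setlist[enumerate]{label=(\alph*)}

\title{Explicit Non-asymptotic Round Lower Bounds for\\
Distributed Optimization with Arbitrary Messages}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Distributed second-order methods use longer messages or heavier local computation to save communication rounds, but the known limits on this saving apply only to algorithms of a prescribed form. In this work, we bound the number of rounds of \emph{every} randomized master-worker protocol, with unlimited local computation and with messages that may be exponentially long in a power of the dimension $n$. For smooth strongly convex objectives with Lipschitz Hessians, we determine the optimal number of rounds up to an absolute constant in high dimension. It is attained by sending one gradient and one Hessian per round, so that neither further information nor local work helps. In particular, no protocol has a local order of convergence above two. We also show that about $n^{1/3}$ rounds are needed for ill-conditioned problems, including empirical risk minimization and linear programming. The key idea is to embed pointer chasing in a smooth convex function whose constants do not depend on the number of pointers. Finally, we extend the bounds to peer-to-peer networks and multi-pass streaming.
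\end{abstract}

\section{Introduction}

Distributed second-order methods spend more on each communication round in order to need fewer rounds. A worker may solve a local subproblem \cite{dane,giant}, send a compressed Hessian \cite{nl,fednl}, or send a full Hessian \cite{agafonov}. Du and You \cite{du} let each worker send a few greedy quasi-Newton updates per round, and obtain a line search free method with explicit global and local rates. These rates depend on the condition number and the dimension. They regard the full potential of second-order methods in the distributed setting as largely open.

The existing lower bounds do not settle this question. Arjevani and Shamir \cite{as} show that $\sqrt\kappa\ln(1/\epsilon)$ rounds are needed for condition number $\kappa$, provided that the iterates are built from local gradients and Hessians in a prescribed way. For unrestricted algorithms they treat a single round. Later bounds also restrict the iterates, e.g., \cite{scaman,yarmoshik}, or let a worker see its function only through an oracle \cite{ws,graph}. These restrictions are essential to the proofs. The hard instances have short descriptions, and one round in which the workers send $O(n^2)$ numbers solves them. Thus it has remained possible that some better summary of a local function, perhaps expensive to compute, saves most of the rounds.

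In this work, we rule this out. Suppose that the local functions are $\mu$-strongly convex and $\omega$-smooth with $L$-Lipschitz Hessians, and that the minimizer has norm at most $R$. Let $\kappa=\omega/\mu$ and $Q=LR/\mu$, and define
\begin{equation}\label{eq:psi}
\begin{gathered}
m_*=\min\{\sqrt\kappa,\,Q^{2/7}\},\qquad Y=\min\{R/\epsilon,\,Q/m_*^{7/2}\},\\
\Psi=m_*\ln(2+Y)+\log_2\log_2\Bigl(4+\frac{\mu}{L\epsilon}\Bigr).
\end{gathered}
\end{equation}
We prove that the optimal number of rounds for finding the minimizer within distance $\epsilon$ is $\Theta(\Psi)$ in high dimension. The dimension needs to grow only logarithmically with the message length. The upper bound follows from known methods \cite{nesterov,kg,carmon}, and our contribution is the lower bound. To our knowledge, it is the first tight round lower bound for this problem that places no restriction on the form of the algorithm.

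Our construction combines three existing ideas. The first is the chain function of oracle complexity \cite{nesterov,ass}, whose links are dealt alternately to two workers as in \cite{as,ws}. The second is pointer chasing \cite{nw,klauck}. The third is to place exponentially many nearly orthogonal vectors in a convex function and to switch most of them off by a threshold, as Feldman \cite{feldman} does in a statistical context. The new ingredient is a convex link that stores a whole table of pointers. Its smoothness constants are independent of the table size, and the minimizer of the resulting chain can be prescribed exactly.

There are also unconditional bounds of other kinds. The works \cite{tl,vww,ka} bound the total number of bits, at levels that a few messages of polynomial length already exceed. Round and pass lower bounds are known for linear programming in fixed dimension \cite{akz}, where the bound is logarithmic in the number of constraints, and for cut problems with exponentially large weights and subquadratic memory \cite{ack}. Overall, the contributions of this work are as follows:
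\begin{enumerate}
\item We give explicit global and local lower bounds for all protocols. They determine the round complexity in high dimension, and they show that Newton's method has the optimal local rate.
\item We show that order $(n/\ln n)^{1/3}$ rounds are necessary for ill-conditioned problems when messages have any fixed polynomial length. This holds even for generalized linear models and linear programs, and it gives a pass lower bound for streaming.
\end{enumerate}
We do not determine the optimal exponent of $n$ in (b); see Remark \ref{rem:gap}.

Section \ref{sec:model} describes the model. Section \ref{sec:instance} constructs the hard instances, and Section \ref{sec:bounds} derives the bounds. All proofs are in the appendices.

\medskip\noindent\textbf{Notation:} $\|\cdot\|$ is the Euclidean norm or the induced norm of a multilinear form, and $D^qf$ is the $q$-th derivative of $f$. We write $\Z_N$ for the integers modulo $N$. Entropy and mutual information $I(\cdot\,;\cdot)$ are measured in nats. The letter $C$ and the symbols $O,\Omega,\Theta$ involve absolute constants only, and $C$ may change from line to line.

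\section{The basics of the master-worker setting and our objective}\label{sec:model}

There are $p\ge2$ workers, and worker $i$ knows a function $f_i:\R^n\to\R$. The master seeks the minimizer $x^*$ of $f=\frac1p\sum_{i=1}^pf_i$. We use the function class of \cite{du}.

\begin{assum}\label{ass}
Each $f_i$ is twice differentiable, and for all $x,y\in\R^n$,
\[
\mu I\preceq\nabla^2f_i(x)\preceq\omega I,\qquad
\|\nabla^2f_i(x)-\nabla^2f_i(y)\|\le L\|x-y\|,
\]
where $0<\mu<\omega$. Moreover, $\|x^*\|\le R$. The value $L=\infty$ means that the second condition is dropped.
\end{assum}

\begin{defn}\label{def:protocol}
Let $t\ge0$ and $B\ge1$ be integers. A \emph{$(t,B)$-protocol} runs for $t$ rounds. In each round:
\begin{enumerate}
\item The master publishes any message computed from the earlier replies. It may name up to $B$ points of $\R^n$.
\item The workers reply simultaneously. Worker $i$ sends at most $B$ bits, which are an arbitrary function of $f_i$ and of everything published so far.
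\item Worker $i$ also returns the exact value and all existing derivatives of $f_i$ at the named points.
\end{enumerate}
All replies are then published. After the last round, the master outputs a point $\hat x$. Shared and private randomness are allowed, and computation is free.
\end{defn}

Part (b) covers local solvers, sketches, quasi-Newton updates and any other summary of $f_i$ in finite precision. Some bound on its length is necessary, since otherwise a worker could send its whole function. Part (c) puts the usual exact-arithmetic first- and second-order methods in the same model.

Our objective is to determine $\mathcal N$, the least $t$ for which some $(t,B)$-protocol achieves $\|\hat x-x^*\|\le\epsilon$ with probability at least $1/2$ on every instance satisfying Assumption \ref{ass}.

\section{The hard instances in the master-worker setting}\label{sec:instance}

\subsection{The bottleneck of using the existing hard instances}

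A chain function couples each coordinate to the next one, so that an oracle reveals one coordinate per query. A worker that knows its links can simply publish all of them. To defeat messages of $B$ bits, the worker must hold many more than $B$ candidate links without knowing which of them matter. This raises three difficulties. The candidates must fit in a dimension far below $B$. The irrelevant ones must not move the minimizer. Their sum must satisfy Assumption \ref{ass} with constants that do not grow with $B$.

\subsection{Hiding the relevant links by pointer chasing}

Let $r_0,\dots,r_{T-1}:\Z_N\to\Z_N$ be independent uniformly random tables. Party $0$ holds the tables of even index, and party $1$ holds those of odd index. Fix $\iota\in\{0,1\}$ and define
\begin{equation}\label{eq:ptr}
b_{-1}=b_0=0,\qquad b_{j+1}=\iota\,b_{j-1}+r_j(b_j),\quad 0\le j<T.
\end{equation}
The case $\iota=0$ is ordinary pointer chasing. For $\iota=1$, the map
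\begin{equation}\label{eq:perm}
\pi_j(b,b')=(b',\,b+r_j(b'))
\end{equation}
is a permutation of $\Z_N^2$ that sends $(b_{j-1},b_j)$ to $(b_j,b_{j+1})$. The following lemma is a version of the classical bound \cite{nw,klauck} for simultaneous messages. We include its proof in Appendix \ref{app:ptr}.

\begin{lem}\label{lem:ptr}
Suppose that the two parties run a deterministic protocol with $t<T$ rounds of simultaneous public messages, whose transcript has entropy at most $\cH$. For $t<j\le T$, the expected total variation distance between the conditional law of $b_j$ given the transcript and the uniform law is at most
\[
\beta=T\sqrt{\frac{\cH+T\ln N}{2N}}.
\]
In particular, any guess of $b_j$ made from the transcript is correct with probability at most $\beta+1/N$.
\end{lem}

\subsection{A smooth convex link that stores a table of pointers}

Fix an integer $m\ge2$ and let $s=8000m^2$. We represent the pointers by unit vectors. The next lemma is the standard incoherence and restricted isometry estimate for random signs \cite{bddw}, and is proved in Appendix \ref{app:code}.

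\begin{lem}\label{lem:code}
For every finite set $\cV$ with $|\cV|\ge2$, there are $k\le Cm^2\ln|\cV|$ and vectors $v_a\in\{\pm k^{-1/2}\}^k$, $a\in\cV$, such that
\begin{align}
|\ip{v_a}{v_b}|&\le\frac1{8m}&&\text{for all }a\ne b,\label{eq:coh}\\
\sum_{a\in\cA}\ip{v_a}{y}^2&\le36\|y\|^2&&\text{for all }y\in\R^k\text{ and }|\cA|\le s.\label{eq:rip}
\end{align}
\end{lem}

Fix a smooth function $\gamma:\R\to\R$ that vanishes on $(-\infty,1/2]$ and whose second derivative is a probability density supported in $[1/2,1]$. Then $\gamma$ is convex and $\gamma'(1)=1$. For a map $\pi:\cV\to\cV$, define
\begin{equation}\label{eq:h}
w_a=(v_a,-v_{\pi(a)})\in\R^{2k},\qquad h_\pi(u)=\sum_{a\in\cV}\gamma(\ip{w_a}{u}).
\end{equation}
If the first half of $u$ points along $v_a$, then $h_\pi$ pulls the second half towards $v_{\pi(a)}$.

By \eqref{eq:rip}, only $O(m^2)$ of the terms can be active on a ball of radius $O(m)$, and the active ones behave like an orthogonal family. Hence the derivatives of $h_\pi$ are bounded on this ball, however large $\cV$ is. A modification outside the ball makes the bounds global. The proof is given in Appendix \ref{app:link}.

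\begin{lem}\label{lem:link}
There is an absolute constant $C_G\ge1$ with the following property. For every permutation $\pi$ of $\cV$, there is a convex $C^\infty$ function $G_\pi:\R^{2k}\to\R$ such that:
\begin{enumerate}
\item $\|D^2G_\pi\|\le C_G$ and $\|D^3G_\pi\|\le C_G$ everywhere.
\item If $a\in\cV$, $1\le\sigma\le m$ and $u=(\sigma v_a,(\sigma-1)v_{\pi(a)})$, then $\nabla G_\pi(u)=w_a$.
\item In a neighborhood of any point $u$, the function $G_\pi$ is determined by $u$ and a list of fewer than $s$ pairs $(a,\pi(a))$.
\end{enumerate}
The identity in (b) also holds for $h_\pi$, with $\pi$ an arbitrary map.
\end{lem}

\subsection{The chain with a prescribed minimizer}

We choose the minimizer first, and then scale each link so that it exerts exactly the required force. Let $c_0=1/(3C_G)$. For $z_1>\dots>z_T>0$, put
\[
\Delta_j=z_j-z_{j+1}\quad(1\le j<T),\qquad \phi_j=\mu\sum_{i=j+1}^Tz_i\quad(0\le j\le T).
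\]

\begin{defn}
The sequence $z$ is \emph{$m$-admissible} if $\|z\|\le R$ and, for $1\le j<T$,
\begin{equation}\label{eq:adm}
z_j\le m\Delta_j,\qquad \phi_j\le c_0(\omega-\mu)\Delta_j,\qquad \phi_j\le c_0L\Delta_j^2.
\end{equation}
\end{defn}

Take $\iota=1$, $\cV=\Z_N^2$, the permutations \eqref{eq:perm}, and $a_j=(b_{j-1},b_j)$. Split the first $Tk$ coordinates of $x\in\R^n$ into blocks $x_1,\dots,x_T\in\R^k$. Define the links
\begin{equation}\label{eq:links}
F_0(x)=-\phi_0\ip{v_{a_1}}{x_1},\qquad
F_j(x)=\phi_j\Delta_j\,G_{\pi_j}\Bigl(\frac{(x_j,x_{j+1})}{\Delta_j}\Bigr),\quad1\le j<T.
\end{equation}
The link $F_j$ depends on the tables only through $r_j$. Fix any two disjoint groups $I_0,I_1$ of at least $p/3$ workers each, which is possible for every $p\ge2$. Set
\begin{equation}\label{eq:inst}
f_i(x)=\frac\mu2\|x\|^2+\frac p{|I_g|}\sum_{j\equiv g\ (\mathrm{mod}\ 2)}F_j(x),\qquad i\in I_g,\ g\in\{0,1\},
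\end{equation}
and give $\frac\mu2\|x\|^2$ to the remaining workers. The minimizer turns out to have the blocks $z_jv_{a_j}$, so that locating it requires following the pointers. This leads to the following lemma, which is proved in Appendix \ref{app:chain}.

\begin{lem}\label{lem:chain}
Let $z\in\R^T$ be $m$-admissible, let $t<T$, and suppose that $n\ge CTm^2\ln(pBmT)$. For a suitable $N$, all instances \eqref{eq:inst} satisfy Assumption \ref{ass}. For every $(t,B)$-protocol, there is one of them on which, with probability at least $0.99$,
\[
\|\hat x-x^*\|\ge\frac12\Bigl(\sum_{j>t}z_j^2\Bigr)^{1/2}.
\]
\end{lem}

\section{Round complexity analysis}\label{sec:bounds}

\subsection{Explicit non-asymptotic lower bounds}

A geometric sequence $z$ gives a global bound, and a doubly exponential one gives a local bound. The proof is given in Appendix \ref{app:main}.

\begin{thm}[Explicit lower bounds for all protocols]\label{thm:main}
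There are absolute constants $c,C>0$ such that the following holds for every $(t,B)$-protocol with $p\ge2$ workers.
\begin{enumerate}
\item \textbf{(Global bound)} Let $m\ge2$ be an integer such that
\[
m^2\le c(\kappa-1),\qquad m^{7/2}4^{t/m}\le cQ,\qquad n\ge Cm^2(t+m)\ln\bigl(pB(t+m)\bigr).
\]
Then there is an instance satisfying Assumption \ref{ass} on which, with probability at least $0.99$,
\[
\|\hat x-x^*\|\ge\frac R8\,4^{-t/m}.
\]
\item \textbf{(Local bound)} Let $L<\infty$ and $n\ge C(t+1)\ln(pB(t+1))$. Then there is an instance satisfying Assumption \ref{ass} on which, with probability at least $0.99$,
\[
\|\hat x-x^*\|\ge\frac\mu L\bigl(c\min\{Q,\kappa-1,1\}\bigr)^{2^t}.
\]
\end{enumerate}
\end{thm}

Newton's method started at the origin satisfies $\|x^t-x^*\|\le(2\mu/L)(Q/2)^{2^t}$. For $Q\le\min\{1,\kappa-1\}$, it therefore matches part (b) round for round, up to the constant that multiplies $Q$.

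Part (a) with $t=m$ applies in every dimension. It shows that merely reducing the error below $R/32$ takes
\begin{equation}\label{eq:three}
\Omega\Bigl(\min\Bigl\{\sqrt\kappa,\ Q^{2/7},\ \Bigl(\frac n{\ln(pBn)}\Bigr)^{1/3}\Bigr\}\Bigr)
\end{equation}
rounds, whenever the minimum exceeds an absolute constant. Thus a global bound can avoid a polynomial dependence on $\kappa$ only by paying polynomially in $Q$ or in $n$.

Combining the two parts with known upper bounds determines the round complexity. The proof is given in Appendix \ref{app:cor}.

\begin{cor}[Optimal number of rounds]\label{cor:opt}
Suppose that $\kappa$, $Q$ and $R/\epsilon$ exceed an absolute constant, and that $n\ge Cm_*^2\Psi\ln(pB\Psi)$, with $m_*$ and $\Psi$ given by \eqref{eq:psi}. Then
\[
\mathcal N=\Theta(\Psi).
\]
The upper bound is attained by a deterministic protocol in which every worker returns the value, gradient and Hessian at one point per round, and nothing else.
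\end{cor}

For example, if $\Psi\le n^{1/4}$ and $p$ is polynomial in $n$, then the corollary allows messages of $\exp(n^{1/5})$ bits for all large $n$.

For $L=\infty$, it gives $\mathcal N=\Theta(\sqrt\kappa\ln(R/\epsilon))$. This is the bound of \cite{as} without the structural assumption, and the accelerated gradient method attains it. The local Hessians of our instances differ by at most $\omega-\mu$. Taking $\omega=\mu+\delta$ therefore gives $\Omega(\sqrt{\delta/\mu}\,\ln(R/\epsilon))$ rounds for $\delta$-similar functions with large $\delta/\mu$, which is the rate of \cite{sliding}.

\subsection{Extensions to empirical risk problems and peer-to-peer networks}

The function $h_\pi$ in \eqref{eq:h} is a generalized linear model (GLM), which is the motivating example in \cite{du}. If we do not ask for small smoothness constants, we can use it without modification. In this subsection, messages consist of bits only, i.e., part (c) of Definition \ref{def:protocol} is dropped. The next result is proved in Appendix \ref{app:glm}.

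\begin{thm}\label{thm:glm}
Let $p=2$ and $m\ge2$. Let $N$ be even, and suppose that $N\ge Cm^5(B+\ln N)$ and $n\ge Cm^3\ln N$. The following holds for every protocol with $m$ rounds and $B$ bits per message.
\begin{enumerate}
\item There are functions $f_i(x)=\frac\mu2\|x\|^2+\sum_l\varphi_{il}(\ip{\xi_{il}}{x})$, with smooth convex losses, features $\xi_{il}\in\{0,\pm1\}^n$, at most $mN$ samples per worker and $\|x^*\|\le R$, on which $\|\hat x-x^*\|\ge R/32$ with probability at least $0.99$.
\item There is a system of at most $2mN$ linear inequalities, split between the workers, whose feasibility the protocol decides correctly with probability at most $0.51$. Its coefficients lie in $\{0,\pm1\}$, and its right-hand sides are $O(n)$.
\end{enumerate}
\end{thm}

With $S\ge n^2$ samples or constraints, $\Omega((n/\ln S)^{1/3})$ rounds are thus needed unless a message has more than $S/n^2$ bits. A streaming algorithm with $q$ passes and $B$ bits of memory yields a protocol with $2q$ rounds, in which the workers hand over the memory state. Hence the same bound holds for the number of passes with $S/n^2$ bits of memory. For comparison, an interior-point method solves linear programs in about $\sqrt n$ passes with about $n^2$ memory, up to logarithmic factors \cite{liu}.

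The bounds also extend to networks, by a simulation argument in the style of \cite{dassarma}. The following corollary removes the restriction on the iterates from the lower bound for paths in \cite{scaman}. Its proof is given in Appendix \ref{app:net}.

\begin{cor}\label{cor:net}
Let $p=3D$ workers lie on a path. In each step, every worker may send $B$ arbitrary bits to each neighbor, and at the end every worker outputs a point. Under the conditions of Corollary \ref{cor:opt}, $\Omega(p\Psi)$ steps are needed for all outputs to be within $\epsilon$ of $x^*$ with probability at least $1/2$.
\end{cor}

\subsection{Comparison with the existing lower bounds}

Table \ref{tab} compares our results with the closest lower bounds. The expression $\Psi$ agrees with the second-order oracle bound of \cite{ass}, apart from the additional factor $\ln(2+Y)$. The main difference lies in the algorithms that are covered.

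\begin{table}[ht]
\centering\small
\caption{Lower bounds on the number of rounds. Constants are omitted.}\label{tab}
\begin{tabular}{|l|l|l|}
\hline
Reference & Algorithms covered & Bound\\\hline
\cite{as} & iterates of a prescribed form & $\sqrt\kappa\ln(1/\epsilon)$\\
\cite{ass} & deterministic, second-order oracle & $\min\{\sqrt\kappa,Q^{2/7}\}+\ln\ln(1/\epsilon)$\\
\cite{bubeck} & parallel first-order oracle, nonsmooth $f$ & $\sqrt n$, up to logarithms\\\hline
Corollary \ref{cor:opt} & all protocols, high dimension & $\Psi$ (tight)\\
Eq.\ \eqref{eq:three} & all protocols, large $\kappa$ and $Q$ & $(n/\ln(pBn))^{1/3}$\\\hline
\end{tabular}
\end{table}

\begin{rem}\label{rem:gap}
Some condition on the dimension is necessary in Corollary \ref{cor:opt}. Each of two workers can compute an $O(n)$-self-concordant barrier for its own truncated epigraph. Path following then needs about $\sqrt n$ Newton rounds, up to logarithmic factors \cite{nn}. We do not know where the optimal exponent lies between $1/3$ and $1/2$. The $\sqrt n$ oracle bound of \cite{bubeck} does not transfer, because a worker that holds that hard function knows the hidden directions.
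\end{rem}

\section{Conclusion}

We have determined the round complexity of distributed smooth strongly convex optimization in high dimension, with no assumption on how messages or iterates are formed. Once gradients and Hessians are sent, neither longer messages nor more local computation can save more than a constant factor. In this regime, the remaining room for distributed quasi-Newton methods is in the cost of a round. The optimal dependence on the dimension for very ill-conditioned problems remains open.

\appendix

\section{Proof of Lemma \ref{lem:ptr}}\label{app:ptr}

Pad the protocol to $T$ rounds with empty messages. In round $\ell$, let the holder of $r_{\ell-1}$ also publish $b_\ell$. It can do so because $b_{\ell-2}$ and $b_{\ell-1}$ are already public. Let $\Pi_\ell$ be the augmented transcript after $\ell$ rounds. Its entropy is at most $\cH'=\cH+T\ln N$.

The tables of the two parties are independent, and every value of $\Pi_\ell$ restricts them to a product set. Hence they remain independent given $\Pi_\ell$.

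Let $\delta_\ell$ be the expected total variation distance between the law of $b_{\ell+1}$ given $\Pi_\ell$ and the uniform law. Since $b_1=r_0(0)$, we have $\delta_0=0$.

Fix $1\le\ell<T$. Let $W$ be the message of the holder of $r_\ell$ in round $\ell$. Let $W'$ be the message of the other party, which contains $b_\ell$. Given $\Pi_{\ell-1}$, the pair $(r_\ell,W)$ is independent of $W'$. Thus, for each $i\in\Z_N$, the law of $r_\ell(i)$ given $\Pi_\ell$ equals its law given $(\Pi_{\ell-1},W)$. Denote the distance of this law from uniform by $e_i=e_i(\Pi_{\ell-1},W)\in[0,1]$.

The transcript $\Pi_\ell$ determines $b_{\ell-1}$ and $b_\ell$, so \eqref{eq:ptr} gives $\delta_\ell=\E\,e_{b_\ell}$. The law of $b_\ell$ given $(\Pi_{\ell-1},W)$ equals its law given $\Pi_{\ell-1}$. Replacing this law by the uniform one yields
\[
\delta_\ell\le\delta_{\ell-1}+\frac1N\sum_{i}\E\,e_i.
\]
By the inequalities of Pinsker and Jensen, and since the entries of $r_\ell$ are independent and uniform,
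\[
\frac1N\sum_i\E\,e_i
\le\Bigl(\frac1{2N}\sum_iI\bigl(r_\ell(i);\Pi_{\ell-1},W\bigr)\Bigr)^{1/2}
\le\Bigl(\frac{I(r_\ell;\Pi_{\ell-1},W)}{2N}\Bigr)^{1/2}
\le\sqrt{\frac{\cH'}{2N}}.
\]
Hence $\delta_\ell\le\beta$ for all $\ell<T$. For $j>t$, the original transcript is a function of $\Pi_{j-1}$. The claim follows from the convexity of the total variation distance. \qed

\section{Proof of Lemma \ref{lem:code}}\label{app:code}

Let $M=|\cV|$, and choose all signs independently and uniformly. By Hoeffding's inequality, \eqref{eq:coh} fails with probability at most $M^2\exp(-k/(128m^2))$.

For \eqref{eq:rip}, it suffices to consider the at most $M^s$ sets $\cA$ of size $\min\{s,M\}$. Let $V_\cA$ be the matrix with columns $v_a$, $a\in\cA$. For fixed unit vectors $y$ and $y'$, Hoeffding's inequality gives
\[
\Pr\bigl(\ip{y}{V_\cA y'}>3\bigr)\le e^{-9k/2}.
\]
The two unit spheres have $1/4$-nets of sizes at most $9^k$ and $9^s$, and $\|V_\cA\|$ is at most twice the maximum of $\ip{y}{V_\cA y'}$ over these nets. Thus $\|V_\cA\|>6$ for some $\cA$ with probability at most
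\[
M^s9^{k+s}e^{-9k/2}\le\exp\bigl(s\ln(9M)-2k\bigr).
\]
Both failure probabilities are below $1/2$ for some $k\le Cm^2\ln M$. \qed

\section{Proof of Lemma \ref{lem:link}}\label{app:link}

\emph{The gradient identity.} Let $\pi$ be any map, and let $u=(\sigma v_a,(\sigma-1)v_{\pi(a)})$ with $1\le\sigma\le m$. Then $\ip{w_a}{u}=1$. For $b\ne a$, we have $-\ip{v_{\pi(b)}}{v_{\pi(a)}}\le1/(8m)$, whether or not $\pi(b)=\pi(a)$. Therefore
\[
\ip{w_b}{u}\le\frac{\sigma+(\sigma-1)}{8m}<\frac14,
\]
and $\nabla h_\pi(u)=\gamma'(1)w_a=w_a$.

\emph{Bounds on a ball.} From now on, $\pi$ is a permutation. Applying \eqref{eq:rip} to $\cA$ and to $\pi(\cA)$ gives
\begin{equation}\label{eq:wrip}
\sum_{a\in\cA}\ip{w_a}{e}^2\le72\|e\|^2\qquad\text{for all }e\in\R^{2k}\text{ and }|\cA|\le s.
\end{equation}
Let $\cA(u)=\{a:\ip{w_a}{u}\ge1/2\}$. The terms of $h_\pi$ outside $\cA(u)$ vanish near $u$.

Suppose that $\|u\|<5m$. If $\cA(u)$ had a subset of size $s$, then \eqref{eq:wrip} with $e=u$ would give $s/4\le1800m^2$, which is false. Hence $|\cA(u)|<s$. Since $\|w_a\|=\sqrt2$, we obtain for $q\in\{2,3\}$ and unit vectors $e_1,\dots,e_q$ that
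\[
|D^qh_\pi(u)[e_1,\dots,e_q]|
\le\sqrt2\,\|\gamma^{(q)}\|_\infty\sum_{a\in\cA(u)}|\ip{w_a}{e_1}\ip{w_a}{e_2}|
\le72\sqrt2\,\|\gamma^{(q)}\|_\infty.
\]
As $h_\pi(0)=0$ and $\nabla h_\pi(0)=0$, it follows that for $\|u\|<5m$,
\begin{equation}\label{eq:hb}
|h_\pi|\le Cm^2,\qquad\|Dh_\pi\|\le Cm,\qquad\|D^2h_\pi\|+\|D^3h_\pi\|\le C.
\end{equation}

\emph{The global function.} Fix two smooth functions $\chi,\zeta$ on $[0,\infty)$. The function $\chi$ equals $1$ on $[0,3]$ and $0$ on $[4,\infty)$. The function $\zeta$ is convex and vanishes on $[0,2]$. Its second derivative has compact support and is at least $1$ on $[3,4]$, and $\zeta'(3)\ge4$. Define
\[
G_\pi(u)=\chi(\|u\|/m)\,h_\pi(u)+Km^2\,\zeta(\|u\|/m),
\]
with an absolute constant $K$ to be chosen.

For $u\ne0$ and $q\le3$, the $q$-th derivative of $\|u\|$ has norm at most $C\|u\|^{1-q}$ in every dimension. Hence the $q$-th derivatives of $\chi(\|u\|/m)$ and $\zeta(\|u\|/m)$ are at most $Cm^{-q}$ for $1\le q\le3$. By \eqref{eq:hb} and the product rule, the first summand of $G_\pi$ has second and third derivatives bounded everywhere by an absolute constant. Let $K$ be this constant. Then (a) holds.

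The second summand is convex. Its Hessian has the eigenvalues $K\zeta''(\tau)$ and $K\zeta'(\tau)/\tau$, where $\tau=\|u\|/m$, and both are at least $K$ for $3\le\tau\le4$. Thus $\nabla^2G_\pi\succeq0$ on this annulus. For $\tau<3$ the first summand equals the convex function $h_\pi$, and for $\tau>4$ it vanishes. Hence $G_\pi$ is convex.

The points in (b) have norm less than $2m$, where $G_\pi=h_\pi$. This proves (b). For (c), list the pairs $(a,\pi(a))$ with $a\in\cA(u)$ if $\|u\|<5m$, and use the empty list otherwise. \qed

\section{Proof of Lemma \ref{lem:chain}}\label{app:chain}

Take $N=(C_1pBmT)^7$, where $C_1$ is a large absolute integer. Lemma \ref{lem:code} gives $k\le Cm^2\ln(pBmT)$, so that $Tk\le n$.

\emph{The function class.} The link $F_0$ is linear. For $j\ge1$, the link $F_j$ is convex, and
\[
\|D^2F_j\|\le C_G\frac{\phi_j}{\Delta_j}\le\frac{\omega-\mu}3,\qquad
\|D^3F_j\|\le C_G\frac{\phi_j}{\Delta_j^2}\le\frac L3
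\]
by Lemma \ref{lem:link}(a) and \eqref{eq:adm}. Links of the same parity involve disjoint blocks, so their sum has a block diagonal Hessian and obeys the same bounds. Since $p/|I_g|\le3$, every $f_i$ satisfies the two inequalities of Assumption \ref{ass}.

\emph{The minimizer.} We have $f=\frac\mu2\|x\|^2+\sum_{j=0}^{T-1}F_j$. Let $x^*$ have the blocks $x_j^*=z_jv_{a_j}$, with all remaining coordinates zero. For $1\le j<T$, put $\sigma_j=z_j/\Delta_j\in[1,m]$. As $a_{j+1}=\pi_j(a_j)$, we get
\[
(x_j^*,x_{j+1}^*)/\Delta_j=\bigl(\sigma_jv_{a_j},(\sigma_j-1)v_{\pi_j(a_j)}\bigr).
\]
By Lemma \ref{lem:link}(b), $\nabla F_j(x^*)$ equals $\phi_jv_{a_j}$ in block $j$ and $-\phi_jv_{a_{j+1}}$ in block $j+1$. Including $F_0$ and using $\phi_T=0$, block $j$ of $\nabla f(x^*)$ is
\[
(\mu z_j+\phi_j-\phi_{j-1})v_{a_j}=0,\qquad1\le j\le T.
\]
Thus $x^*$ is the minimizer, and $\|x^*\|=\|z\|\le R$.

\emph{Reduction to pointer chasing.} Fix all random coins of the protocol, and let the tables be random. Party $g$ knows the functions of all workers in $I_g$. The other workers hold a known function, and the messages of the master are determined by the earlier replies.

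It remains to handle the exact replies in Definition \ref{def:protocol}(c). For each named point, a worker publishes instead the list from Lemma \ref{lem:link}(c) for each of its links, and $a_1$ for the link $F_0$. These data determine its function near that point, and hence the exact reply. For each link they take at most $(N^4+1)^s\le N^{5s}$ values. We obtain a two-party protocol with $t$ rounds, whose transcript determines $\hat x$ and has entropy at most
\[
\cH=TpB(2+5sT\ln N)\le CpBm^2T^2\ln N.
\]
With $\beta$ as in Lemma \ref{lem:ptr}, we have $(T\beta)^2\le CpBm^2T^6\ln N/N$. Hence $T(\beta+1/N)\le0.01$ if $C_1$ is large enough.

\emph{Decoding.} By \eqref{eq:coh}, distinct vectors $v_a$ are more than $1$ apart. If $\|\hat x_j-z_jv_{a_j}\|<z_j/2$, then $a_j$ is the only element of $\cV$ with this property, so $b_j$ can be read off from $\hat x$. For each $j>t$, this has probability at most $\beta+1/N$ by Lemma \ref{lem:ptr}. By the union bound, with probability at least $0.99$ we have $\|\hat x_j-x_j^*\|\ge z_j/2$ for all $j>t$.

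This holds for every value of the coins. By averaging, there is a fixed choice of the tables for which it holds with probability at least $0.99$ over the coins. \qed

\section{Proof of Theorem \ref{thm:main}}\label{app:main}

Let $c=c_0/16$.

\subsection{Proof of part (a)}
Take $T=t+m$ and
\begin{equation}\label{eq:geo}
z_j=\frac R{\sqrt m}\Bigl(1-\frac1m\Bigr)^{j-1},\qquad1\le j\le T.
\end{equation}
Since $1-(1-1/m)^2\ge1/m$, we have $\|z\|\le R$. Moreover, $\Delta_j=z_j/m$ and $\phi_j\le\mu mz_j$. Since $(1-1/m)^m\ge1/4$,
\begin{equation}\label{eq:low}
z_j\ge\frac R{\sqrt m}\,4^{-1-t/m}\qquad\text{for all }j\le T.
\end{equation}
The first condition in \eqref{eq:adm} holds with equality. The second follows from $m^2\le c_0(\kappa-1)$. The third follows from $z_j\ge\mu m^3/(c_0L)$, which is implied by \eqref{eq:low} and $m^{7/2}4^{t/m}\le c_0Q/4$.

Thus $z$ is $m$-admissible. There are $m$ indices $j>t$, so Lemma \ref{lem:chain} and \eqref{eq:low} give an error of at least $\frac12R\,4^{-1-t/m}$. \qed

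\subsection{Proof of part (b)}
Take $m=2$ and $T=t+1$, and set
\[
\rho=\frac{8\mu}{c_0L},\qquad\theta=c\min\{Q,\kappa-1,1\},\qquad z_j=\rho\,\theta^{2^{j-1}}.
\]
Then $z_{j+1}=z_j^2/\rho\le\theta z_j\le z_j/2$. Hence $z_j\le2\Delta_j$, $\phi_j\le2\mu z_{j+1}$, and $\|z\|\le2\rho\theta\le R$. Furthermore,
\[
\phi_j\le4\mu\theta\Delta_j\le c_0(\omega-\mu)\Delta_j,\qquad
\phi_j\le\frac{2\mu z_j^2}\rho=\frac{c_0Lz_j^2}4\le c_0L\Delta_j^2.
\]
Thus $z$ is $2$-admissible. Lemma \ref{lem:chain} gives an error of at least $z_{t+1}/2\ge(\mu/L)\theta^{2^t}$. \qed

\section{Proof of Corollary \ref{cor:opt}}\label{app:cor}

\emph{Lower bound.} Let $m=\lfloor c_1m_*\rfloor$, where $c_1>0$ is an absolute constant so small that $c_1^2\le c/2$ and $2c_1^{7/2}\le c$. As $\kappa$ and $Q$ are large, we have $m\ge4$ and $m^2\le c(\kappa-1)$. Note that $Y\ge1$, and put
\[
t_1=\Bigl\lfloor\frac m2\log_4(2+Y)\Bigr\rfloor\ge1.
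\]
Then $4^{t_1/m}\le2\sqrt Y$, so that
\[
m^{7/2}4^{t_1/m}\le2c_1^{7/2}m_*^{7/2}Y\le cQ.
\]
By Theorem \ref{thm:main}(a), $t_1$ rounds leave an error of at least $R/(16\sqrt Y)\ge\sqrt{R\epsilon}/16$. This exceeds $\epsilon$ when $R/\epsilon>256$. Here $t_1=\Theta(m_*\ln(2+Y))$.

Next, let $t_2\ge0$ be the largest integer with $(\mu/L)c^{2^{t_2}}>\epsilon$. If there is none, then the second term of $\Psi$ is $O(1)$. Otherwise $t_2$ equals that term up to an additive constant, and $t_2$ rounds fail by Theorem \ref{thm:main}(b).

In both cases the number of rounds is $O(\Psi)$, so the assumed bound on $n$ suffices. The larger of the two numbers is $\Omega(\Psi)$.

\emph{Upper bound.} One round provides the value, gradient and Hessian of $f$ at one point. Suppose that a point within distance $r$ of $x^*$ is known. We use two published results on reaching an objective gap $\eta$ from this point:
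\begin{enumerate}
\item The accelerated gradient method needs $O(1+\sqrt{\omega r^2/\eta})$ gradients \cite{nesterov}.
\item The optimal second-order methods need $O(1+(Lr^3/\eta)^{2/7})$ oracle calls \cite{kg,carmon}.
\end{enumerate}
By strong convexity, $\eta=\mu r^2/8$ gives distance $r/2$. For $r\ge\mu/L$, halving $r$ thus costs $O(\min\{\sqrt\kappa,(Lr/\mu)^{2/7}\})$ rounds.

Start from $r=R$, and halve while $r>\max\{\epsilon,\mu/L\}$. At most $1+\log_2Y$ stages have $Lr/\mu\ge m_*^{7/2}$, and each of them costs $O(m_*)$. The costs of the other stages are bounded by a geometric series with sum $O(m_*)$.

Once $r\le\mu/L$, use Newton's method, for which $\|x^+-x^*\|\le\frac L{2\mu}\|x-x^*\|^2$. It reaches distance $\epsilon$ in $O(\log_2\log_2(4+\mu/(L\epsilon)))$ further rounds. \qed

\section{Proof of Theorem \ref{thm:glm}}\label{app:glm}

Take $\iota=0$, $\cV=\Z_N$, $\pi_j=r_j$ and $a_j=b_j$. In both parts $T\le2m$, so $Tk\le n$ by Lemma \ref{lem:code}. The transcript has entropy at most $4mB$. The assumption on $N$ therefore gives $T(\beta+1/N)\le0.01$ in Lemma \ref{lem:ptr}.

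\subsection{Proof of part (a)}
Use \eqref{eq:geo} with $t=m$ and $T=2m$, and replace $G_{\pi_j}$ by $h_{\pi_j}$ in \eqref{eq:links}. Each worker holds $m$ links. Each link is a sum of at most $N$ smooth convex functions of linear forms. These forms have coefficients in $\{0,\pm1\}$ after the factor $k^{-1/2}$ is absorbed into the loss.

The computation of the minimizer in Appendix \ref{app:chain} uses only convexity, the condition $z_j\le m\Delta_j$ and the gradient identity. All three remain valid by the last sentence of Lemma \ref{lem:link}. The decoding step is unchanged, and \eqref{eq:low} gives the error $R/32$. \qed

\subsection{Proof of part (b)}
Take $T=m+1$ and consider the inequalities
\begin{align*}
\ip{v_{b_1}}{x_1}&\ge T,\\
\ip{v_a}{x_j}-\ip{v_{r_j(a)}}{x_{j+1}}&\le1&&(a\in\Z_N,\ 1\le j<T),\\
\ip{v_a}{x_T}&\le1/2&&(a\in\Z_N\text{ even}).
\end{align*}
The first is given to the holder of $r_0$, those in the second line to the holder of $r_j$, and the rest to either worker. Multiplying by $\sqrt k$ brings them to the stated form.

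The first two lines imply $\ip{v_{b_T}}{x_T}\ge1$, so the system is infeasible if $b_T$ is even. If $b_T$ is odd, then $x_j=(T+1-j)v_{b_j}$ is feasible. Indeed, the first inequality and those with $a=b_j$ in the second line hold with equality, and all others follow from \eqref{eq:coh}.

Deciding feasibility thus amounts to finding the parity of $b_{m+1}$. By Lemma \ref{lem:ptr}, a deterministic protocol with $m$ rounds succeeds with probability at most $1/2+\beta\le0.51$. Averaging over the coins completes the proof. \qed

\section{Proof of Corollary \ref{cor:net}}\label{app:net}

In \eqref{eq:inst}, let $I_0$ be the first $D$ workers and $I_1$ the last $D$ workers. Fix all coins. The middle workers hold a known function, so their states are determined by the messages that workers $D$ and $2D+1$ have sent into the middle.

Divide the steps into phases of length $D$, and suppose that these messages are public at the start of a phase. A message sent by worker $2D+1$ during the phase cannot influence worker $D$ before the phase ends. Hence a worker of $I_0$, which knows the common function of its group, can compute all $D$ messages that worker $D$ sends into the middle during the phase. The same holds for $I_1$ and worker $2D+1$. One simultaneous round with $D(B+1)\le pB$ bits per worker publishes both sequences.

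Thus $Dt$ steps are simulated by a $(t,pB)$-protocol on the instances \eqref{eq:inst}, and its transcript determines the output of a middle worker. Replacing $B$ by $pB$ changes the condition on $n$ only by a constant factor. By Appendix \ref{app:cor}, such a protocol fails for some $t=\Omega(\Psi)$. \qed

\end{document}
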